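\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sA}{\slashed{\mathcal{A}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tn}{\tilde\nabla}
\newcommand{\tD}{\tilde D}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\bPsi}{\boldsymbol{\Psi}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\cost}{\mathfrak{c}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\dM}{\partial M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}

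\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Scalar curvature rigidity of horoballs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study complete spin manifolds of dimension $n\ge3$ with scalar curvature at least $-n(n-1)$ which agree with hyperbolic space outside a horoball.
Nothing further is assumed about the part that replaces the horoball.
For $n\le5$, we show that such a manifold is hyperbolic space.
For $n\ge6$, we give explicit counterexamples which differ from hyperbolic space only between two horospheres.
The rigidity statement is the equality case of an inequality of Brown--York type for noncompact boundaries $\R^k\times Q$, where $Q$ is closed and carries a parallel spinor.
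This inequality holds precisely when $k\le4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lower bounds on scalar curvature are local conditions with strong global consequences.
By the positive mass theorem of Schoen and Yau \cite{SY} and Witten \cite{Wi}, Euclidean space cannot be altered on a compact set while keeping the scalar curvature nonnegative.
Min-Oo \cite{MO} found the hyperbolic counterpart: a complete spin manifold with $\scal\ge-n(n-1)$ which agrees with $\Hyp^n$ outside a compact set is $\Hyp^n$.
This was extended by Andersson and Dahl \cite{AD} and led to the hyperbolic positive mass theorems of \cite{XW,CH,ACG}.

The picture changes when the deformation may reach infinity.
Carlotto and Schoen \cite{CS} posed the problem of optimal localisation, that is, of finding the regions to which a nontrivial deformation can be confined.
They showed that in Euclidean space a cone of any aperture suffices, and Mao and Tao \cite{MT} found thinner regions.
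Chru\'sciel and Delay \cite{CD} confined deformations of hyperbolic space to a half-space.
An increasing family of tangent Euclidean balls exhausts a half-space, so Euclidean rigidity is lost in this limit.
In hyperbolic space the limit is a \emph{horoball}, which has only one point at infinity.
Neither the rigidity theorems nor the gluing constructions apply to it.

One may also phrase the question in terms of the boundary.
A horosphere is intrinsically $\R^{n-1}$ and has mean curvature $n-1$, and we ask whether these data admit another filling.
For compact boundaries, such problems have been studied extensively since the work of Shi and Tam \cite{ST} on the Brown--York mass.
Negative scalar curvature bounds are treated in \cite{HMR,BTW}, and toroidal boundaries in \cite{AHK,YW}.
The rigidity of cusps and of other parabolic quotients of $\Hyp^n$ was discussed by Gromov \cite{Gr}; see \cite{ACG,HHLS} for proofs and for the topological hypotheses they require.
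Most recently, Chow \cite{Chow} showed that a complete spin filling with $\scal\ge-n(n-1)$ and mean curvature at least $n-1$ is a cusp, provided its boundary is closed and carries a harmonic spinor.
Noncompact boundaries occur in the work of Almaraz and de Lima \cite{AL}, who prescribe the geometry at infinity.
To our knowledge, the rigidity of the horoball itself has remained open.

In this paper, we settle this question for spin manifolds.
The answer depends on the dimension: horoballs are rigid for $n\le5$ (Corollary~\ref{Cor:Horoball}) and flexible for $n\ge6$ (Theorem~\ref{Thm:Flex}).
More generally, Theorem~\ref{Thm:Mass} gives a sharp bound for the total mean curvature of a boundary $\R^k\times Q$ with $k\le4$, in every dimension $n$.
We need no asymptotics, no bounded geometry and no comparison map to the model.

The number four has a simple heuristic origin.
For a small deformation of the horospheres by a tracefree tensor $S$, the curvature bound becomes $\sum\partial_i\partial_jS_{ij}\ge c|S|^2$.
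Testing against cutoff functions, as in the method of Mitidieri and Pohozaev \cite{MP}, excludes nontrivial solutions on $\R^k$ for $k\le4$.
Here two derivatives fall on the cutoff function $f$.
In Witten's argument only one does, and the resulting error $\int|\nabla f|^2$ can be made small only for $k\le2$.
Moreover, an arbitrary filling has neither a tensor $S$ nor coordinates in which to integrate by parts.

We overcome this by showing that the error in Witten's argument is almost entirely used up.
The curvature bound gives an upper bound for the energy of certain spinors with cut-off boundary values.
We prove a matching lower bound which involves no curvature at all.
It rests on a divergence-free vector field built from the spinor itself.
The missing coordinates are supplied by solving $k+2$ boundary value problems at once and reading off the position from the ratios of the lengths of the solutions.
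Families of Witten spinors have been used as substitutes for a frame before, for instance by Finster and Kath \cite{FK}.

The upper bound is obtained in Section~\ref{Sec:Dirac}.
It uses the regularity theory for local boundary conditions of B\"ar and Ballmann \cite{BB} and B\"ar and Bandara \cite{BBan}.
Sections~\ref{Sec:Calib}--\ref{Sec:Lower} contain the lower bound, and Section~\ref{Sec:Rigid} combines the two.
The counterexamples are constructed in Section~\ref{Sec:Flex}, which can be read independently.

\section{Setting and main results}

\subsection{Notation}

Let $n\ge3$ and $m=n-1$.
Manifolds and metrics are smooth unless stated otherwise, and completeness is meant in the sense of metric spaces.
The outward unit normal of a boundary is $\nu$.
Its mean curvature $H$ is normalised so that the Euclidean unit ball has $H=m$.
We identify vectors and covectors, and $\norm{\cdot}_K$ is the $L^2$-norm over $K$.

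Let $\Sigma=\R^k\times Q$ be a Riemannian product of dimension $m$, where $k\ge1$ and $Q$ is closed and connected, possibly a point.
For $x\in\R^k$ we put $\ell=(1+|x|^2)^{1/2}$.
For an interval $I$ we set
\[
\cC_I=(I\times\Sigma,\ dt^2+e^{2t}g_\Sigma).
\]
If $Q$ is scalar flat, then $\cC_I$ has scalar curvature $-nm$.
If $Q$ is a point, then $\cC_\R=\Hyp^n$ and $\cC_{(-\infty,0]}$ is a horoball.

Both $a\lesssim b$ and $a=O(b)$ stand for $|a|\le Cb$.
Outside Section~\ref{Sec:Flex}, the constant $C$ depends only on $n$, on an upper bound for the volume of $Q$, and on cutoff functions fixed once and for all.
A further dependence on a parameter $\eps$ is shown by writing $\lesssim_\eps$ or $C_\eps$.

\subsection{Fillings and rigidity}

We work under the following assumptions.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $M$ is a complete connected Riemannian spin manifold of dimension $n$ with boundary, and $\scal\ge-n(n-1)$.
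\item\label{F2} $\dM$ is isometric to $\R^k\times Q$, and $Q$ has a nonzero parallel spinor for the induced spin structure.
\item\label{F3} $H\ge0$, and the positive part of $m-H$ is integrable over $\dM$.
\end{enumerate}
The condition on $Q$ is void if $Q$ is a point.
In general, it implies that $Q$ is Ricci flat.
By \ref{F3}, the quantity
\[
\mass(M)=\int_{\dM}(m-H)\ \in[-\infty,\infty)
\]
is well defined.

\begin{theorem}\label{Thm:Mass}
Assume \ref{F1}--\ref{F3} and $k\le4$.
Then $\mass(M)\ge0$.
Equality holds if and only if $M$ is isometric to $\cC_{(-\infty,0]}$ with $\Sigma=\dM$.
\end{theorem}

In particular, $M$ is this warped product as soon as \ref{F1} and \ref{F2} hold with $k\le4$ and $H\ge m$.

\begin{corollary}\label{Cor:Horoball}
Let $3\le n\le5$ and let $M$ be a complete connected spin $n$-manifold without boundary satisfying $\scal\ge-n(n-1)$.
If an open subset of $M$ is isometric to the complement of a closed horoball in $\Hyp^n$, then $M$ is isometric to $\Hyp^n$.
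\end{corollary}

\begin{remark}
The same proof applies to $\cC_\R=\Hyp^n/\mathbb{Z}^l$ for any $n$, provided $1\le m-l\le4$ and the torus inherits the spin structure with parallel spinors.
Some hypothesis of this kind is necessary, even for compactly supported deformations \cite{HHLS}.
We do not know whether the spin assumption can be removed from Corollary~\ref{Cor:Horoball}.
\end{remark}

\subsection{Sharpness}

Both assertions of Theorem~\ref{Thm:Mass} fail for $k\ge5$.

\begin{theorem}\label{Thm:Flex}
Let $k\ge5$, let $Q$ be scalar flat and let $d>0$.
\begin{enumerate}[label=(\roman*)]
\item\label{Flex1} There is a complete metric on $\R\times\Sigma$ which satisfies $\scal>-n(n-1)$ for $-d<t<0$ and equals that of $\cC_\R$ elsewhere.
\item\label{Flex2} There is a complete metric on $(-\infty,0]\times\Sigma$ with $\scal\ge-n(n-1)$ which induces $g_\Sigma$ on the boundary, and for which $H-m$ is positive and integrable.
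\end{enumerate}
In particular, Corollary~\ref{Cor:Horoball} is false for every $n\ge6$.
\end{theorem}

\section{The modified Dirac operator}\label{Sec:Dirac}

Until the end of Section~\ref{Sec:Rigid} we assume \ref{F1} and \ref{F2}.

\subsection{Spinors}

Let $\Cl$ be the real Clifford algebra of $\R^n$ with the sign convention $v^2=|v|^2$, and let $e_0,\dots,e_m$ be the standard basis of $\R^n$.
We identify $\R^k$ with the span of $e_1,\dots,e_k$.
We use the Clifford-linear spinor bundle $\cS=P_{\mathrm{Spin}}\times_{\mathrm{Spin}(n)}\Cl$, cf.\ \cite[II.7]{LM}.
Tangent vectors act on $\cS$ from the left, and $\Cl$ acts from the right.
These actions commute and are parallel, and unit vectors act as symmetric involutions.
Consequently, right multiplication by a product of two or three distinct basis vectors is skewsymmetric.

With a local orthonormal frame $X_1,\dots,X_n$, put
\[
D=\sum_jX_j\nabla_{X_j},\qquad
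\tn_X\Phi=\nabla_X\Phi-\tfrac12X\Phi e_0,\qquad
\tD\Phi=\sum_jX_j\tn_{X_j}\Phi=D\Phi-\tfrac n2\Phi e_0 .
\]
In our convention $D$ is formally skewadjoint and $D^2=-\nabla^*\nabla-\frac14\scal$.

Along the boundary, the involution $\Phi\mapsto\nu\Phi e_0$ splits $\cS$ into eigenbundles $\cS_\pm$, and we write $\Phi=\Phi_++\Phi_-$.
The intrinsic connection $\nabla^\Sigma_X=\nabla_X-\frac12(\nabla_X\nu)\nu$ preserves this splitting.
The boundary operator $A=\sum_jX_j\nu\nabla^\Sigma_{X_j}$, where the sum is over a tangential frame, is formally selfadjoint and interchanges $\cS_+$ and $\cS_-$.
For compactly supported $\Phi$, Green's formula gives the familiar identity
\begin{align}
\norm{\tn\Phi}_M^2-\norm{\tD\Phi}_M^2&+\tfrac14\int_M(\scal+nm)|\Phi|^2
=\int_{\dM}\ip{\tn_\nu\Phi-\nu\tD\Phi,\Phi}\notag\\
&=\int_{\dM}\Big(2\ip{A\Phi_+,\Phi_-}-m|\Phi_-|^2-\tfrac12(H-m)|\Phi|^2\Big).\label{Eq:Lich}
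\end{align}

By \ref{F2}, there is a $\nabla^\Sigma$-parallel unit section $\sigma$ over $\dM$ with
\begin{equation}\label{Eq:sigma}
\nu\sigma=\sigma e_0\qquad\text{and}\qquad\partial_i\,\sigma=\sigma e_i\quad(1\le i\le k),
\end{equation}
where $\partial_i$ acts by Clifford multiplication.
Indeed, the frames beginning with $\nu,\partial_1,\dots,\partial_k$ reduce the structure group to $\mathrm{Spin}(m-k)$.
The even part of the algebra generated by $e_{k+1},\dots,e_m$ commutes with $e_0,\dots,e_k$, and its complexification contains the spinor representation.
It therefore contains a unit vector fixed by the holonomy of $Q$.

\subsection{Attaching a collar}

Let $0<w\le1$ and let $\Sigma$ be $\dM$ with its metric multiplied by $e^{2w}$.
From now on, $x$ denotes Euclidean coordinates for this metric.
We glue $\cC=\cC_{[-w,0]}$ to $M$ along $\{t=-w\}$, using normal coordinates.
The result is a complete spin manifold $\hat M$ with boundary $\Sigma=\{t=0\}$, whose metric is continuous and piecewise smooth.
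A section over $\hat M$ is \emph{admissible} if it is continuous, has compact support, and is smooth on $M$ and on $\cC$.

Over $\cC$ we put $\nu=\partial_t$ and identify vectors and spinors at different heights by parallel transport.
Then, for $X$ tangent to $\Sigma$,
\begin{equation}\label{Eq:Collar}
\tn_\nu\Phi=\partial_t\Phi-\tfrac12(\Phi_+-\Phi_-),\qquad
\tn_X\Phi=e^{-t}\nabla^\Sigma_X\Phi+X\nu\Phi_- .
\end{equation}

The following is the only place where the scalar curvature bound is used.
For compact boundary, estimates of this form appear in \cite{HM,Chow}.

\begin{lemma}\label{Lem:Upper}
For $f\in C_c^\infty(\R^k)$ and $\lambda>0$ there is an admissible $\Phi$ with $\Phi_+=f\sigma$ on $\Sigma$ and
\[
\norm{\tn\Phi}_{\hat M}^2+m\norm{\Phi_--\tfrac1m\sigma(\nabla f)e_0}_\Sigma^2+\tfrac12\int_{\dM}(H-m)|\Phi|^2
\le\tfrac1m\norm{\nabla f}_\Sigma^2+\lambda .
\]
\end{lemma}

\begin{proof}
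We first show that $\tD$ maps the admissible sections with $\Phi_+=0$ on $\Sigma$ onto a dense subspace of $L^2$.
Let $\Xi\in L^2$ be orthogonal to this subspace.
Then $D\Xi=-\frac n2\Xi e_0$, and $\Xi_-=0$ on $\Sigma$, both in the weak sense.
The system is elliptic with locally Lipschitz leading coefficients and locally bounded lower order terms.
By Friedrichs' mollifier lemma, $\Xi$ is in $H^1_{\mathrm{loc}}$ in the interior of $\hat M$.

A local boundary condition is elliptically regular if it comes from an orthogonal splitting which is interchanged by the symbol of the boundary operator; see \cite[Corollary~7.23]{BB} and, for noncompact boundary, \cite[Section~7.5]{BBan}.
This means that weak solutions are in $H^1_{\mathrm{loc}}$ up to the boundary.
The statement is local and applies near $\Sigma$.

The vector field $E$ given by $\ip{E,X}=\ip{X\Xi,\Xi e_0}$ thus lies in $W^{1,1}_{\mathrm{loc}}$.
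It satisfies $|E|\le|\Xi|^2$ and $\dv E=-n|\Xi|^2$, and $\ip{E,\nu}=|\Xi|^2$ on $\Sigma$.
Hence $n\int\chi|\Xi|^2\le\sup|\nabla\chi|\,\norm{\Xi}_{\hat M}^2$ for every compactly supported Lipschitz function $\chi\ge0$.
By completeness, we may let $\chi\to1$ with $\sup|\nabla\chi|\to0$, so $\Xi=0$.

Consequently, there is an admissible $\Phi$ with $\Phi_+=f\sigma$ on $\Sigma$ and $\norm{\tD\Phi}_{\hat M}^2\le\lambda$.
We add the identities \eqref{Eq:Lich} for $M$ and for $\cC$.
The terms on $\dM$ cancel except for $-\frac12(H-m)|\Phi|^2$.
On $\Sigma$ we have $A\Phi_+=\sigma(\nabla f)e_0$ by \eqref{Eq:sigma}, and completing the square gives the claim.
\end{proof}

\section{The calibration identity}\label{Sec:Calib}

The computations in this section are local and hold on any Riemannian spin manifold.

\subsection{The frame of a spinor}

Let $\Phi$ be a nowhere vanishing smooth section of $\cS$, or of a direct sum of copies of $\cS$.
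Put
\[
N=|\Phi|^2,\qquad\phi=N^{-1/2}\Phi,\qquad\cA=N^{-1/2}\tn\Phi,\qquad\sA=\sum_jX_j\cA_{X_j}.
\]
We define vector fields $J$ and $v_0,\dots,v_k$, and associated remainders, by
\[
\ip{J,X}=\ip{\cA_X,\phi},\qquad\ip{v_a,X}=\ip{X\phi,\phi e_a},\qquad
r_a=\phi e_a-v_a\phi,\qquad\delta^2=\sum_{a=0}^k|r_a|^2 .
\]
Since $X\mapsto X\phi$ is isometric and $r_a$ is orthogonal to its image,
\begin{equation}\label{Eq:Gram}
\ip{v_a,v_b}=\ip{e_a,e_b}-\ip{r_a,r_b}.
\end{equation}
In particular, $|v_a|\le1$ and $|r_a|\le1$.

\begin{lemma}\label{Lem:Basic}
We have
\begin{gather}
\nabla\log N=v_0+2J,\qquad\dv(Nv_0)=N\big(n+2\ip{\sA,\phi e_0}\big),\label{Eq:Basic}\\
\big|v_0(|r_a|^2)\big|\le2|r_a|\big(|r_0|+2|\cA_{v_0}|\big).\label{Eq:Rate}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{Eq:Basic} follow from $X(N)=2\ip{\nabla_X\Phi,\Phi}$ and $\dv(Nv_0)=2\ip{D\Phi,\Phi e_0}$.
Next, $\nabla_X\phi$ is the part of $\cA_X+\frac12X\phi e_0$ orthogonal to $\phi$.
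Also $v_a\phi e_a=|v_a|^2\phi+v_ar_a$ with $v_ar_a\perp\phi$.
Therefore
\[
v_0(|v_a|^2)=4\ip{v_a\phi e_a,\nabla_{v_0}\phi}=2\ip{v_ar_a,\,2\cA_{v_0}+v_0r_0},
\]
and \eqref{Eq:Rate} follows from $|r_a|^2=1-|v_a|^2$.
\end{proof}

\subsection{A divergence-free vector field}

Now let $\theta$ be a smooth $\R^k$-valued function with $|\theta|\le1$.
For quantities indexed by $i=1,\dots,k$ we write $v_\theta=\sum_i\theta_iv_i$, and so on.
With $X^\top=X-\ip{X,v_0}v_0$, define the spinor-valued one-form $\omega=\omega(\Phi,\theta)$ by
\begin{equation}\label{Eq:omega}
\omega_X=\ip{v_\theta,X}\Phi-\tfrac1mX^\top\Phi\,\theta .
\end{equation}
We will see that, to leading order, $\tn\Phi$ has this form for a slowly cut-off Killing spinor in the model.
The deviation is measured by
\[
\beta=N^{-1/2}(\tn\Phi-\omega)\qquad\text{and}\qquad\err=|\beta|+\delta .
\]
We also need the vector fields $\kappa_i$ given by $\ip{\kappa_i,X}=\ip{(\cA_X-X\sA)e_ie_0,\phi}$.

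\begin{lemma}\label{Lem:Algebra}
We have
\begin{gather}
|\sA|+|\cA_{v_0}|\lesssim|\beta|+\delta|\theta|,\label{Eq:Normal}\\
J=\tfrac{m-1}mv_\theta+O(\err),\qquad\kappa_i=O(\err),\qquad
|\omega|^2=\tfrac{m-1}mN|\theta|^2\big(1+O(\delta)\big).\label{Eq:Components}
\end{gather}
\end{lemma}

\begin{proof}
Write $\cA=\hat\omega+\beta$ with $\hat\omega=N^{-1/2}\omega$.
By \eqref{Eq:Gram}, both
\[
\sum_jX_j\hat\omega_{X_j}=v_\theta\phi-\tfrac{n-|v_0|^2}m\phi\theta
\quad\text{and}\quad
\hat\omega_{v_0}=\ip{v_\theta,v_0}\phi-\tfrac{1-|v_0|^2}mv_0\phi\theta
\]
are $O(\delta|\theta|)$, which gives \eqref{Eq:Normal}.
The element $\theta e_ie_0$ is the sum of $\theta_ie_0$ and a trivector.
As bivectors and trivectors act skewsymmetrically from the right,
\[
\ip{\hat\omega_Xe_ie_0,\phi}=-\tfrac1m\theta_i\ip{X^\top,v_0}.
\]
Furthermore,
\begin{align*}
\ip{\hat\omega_X,\phi}&=\ip{v_\theta,X}-\tfrac1m\ip{v_\theta,X^\top},\\
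|\hat\omega|^2&=|v_\theta|^2-\tfrac2m\ip{v_\theta,v_\theta^\top}+\tfrac1{m^2}\big(m+|r_0|^4\big)|\theta|^2 .
\end{align*}
Together with \eqref{Eq:Gram} and \eqref{Eq:Normal}, these formulas yield \eqref{Eq:Components}.
\end{proof}

Writing $X\wedge Y=\frac12(XY-YX)$, consider the two-forms
\[
b_i(X,Y)=\ip{(X\wedge Y)\phi e_ie_0,\phi}=\ip{Y\phi e_i,X\phi e_0}.
\]
With $\dv b=\sum_j(\nabla_{X_j}b)(X_j,\cdot)$, we put
\[
Z_i=N^{m-1}\dv(N^{1-m}b_i).
\]
Then $N^{1-m}Z_i$ is divergence free.
On a hypersurface $\Sigma'$ with unit normal $\nu$,
\begin{equation}\label{Eq:Flux}
\ip{Z_i,\nu}=-N^{m-1}\dv_{\Sigma'}\big(N^{1-m}b_i(\nu,\cdot)\big),
\end{equation}
which depends only on the restriction of $\Phi$ to $\Sigma'$.
The exponent $1-m$ is chosen so that the leading terms of $Z_i$ cancel.

\begin{lemma}\label{Lem:Z}
We have $Z_i=2(m-1)\theta_iv_0+O(\err)$ and
\[
N\ip{Z_\theta,\nabla\log N}=2m\ip{\tn\Phi,\omega}+O\big(N|\theta|\err^2+N|\theta|^2\err\big).
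\]
\end{lemma}

\begin{proof}
The map $\Phi\mapsto(X\wedge Y)\Phi e_ie_0$ is symmetric, and
\[
\sum_j(X_j\wedge Y)\nabla_{X_j}\Phi=\nabla_Y\Phi-YD\Phi=\tn_Y\Phi-Y\tD\Phi-\tfrac m2Y\Phi e_0 .
\]
Hence $\dv(Nb_i)=N(mv_i+2\kappa_i)$, that is,
\begin{equation}\label{Eq:Z}
Z_i=mv_i+2\kappa_i-m\,b_i(v_0+2J,\cdot).
\end{equation}
From $v_0\phi e_0=\phi+O(\delta)$ we get $b_i(v_0,\cdot)=v_i+O(\delta)$.
Similarly, for unit vectors $Y$,
\[
b_i(v_\theta,Y)=\ip{Y\phi e_ie_0\theta,\phi}+O(\delta)=-\theta_i\ip{v_0,Y}+O(\delta).
\]
The first claim now follows from \eqref{Eq:Components}.

By antisymmetry, the last term in \eqref{Eq:Z} is orthogonal to $\nabla\log N=v_0+2J$.
Thus
\[
\ip{Z_\theta,\nabla\log N}=m\ip{v_\theta,v_0}+4\ip{\kappa_\theta,J}+2\big(m\ip{v_\theta,J}+\ip{\kappa_\theta,v_0}\big).
\]
The first two terms are $O(|\theta|\err^2+|\theta|^2\err)$ by \eqref{Eq:Gram} and \eqref{Eq:Components}.
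For the last one, compare
\begin{align*}
m\ip{\cA,\hat\omega}-m\ip{v_\theta,J}&=\ip{\cA_{v_0},v_0\phi\theta}-\ip{\sA,\phi\theta},\\
\ip{\kappa_\theta,v_0}&=\ip{\cA_{v_0},\phi e_0\theta}-\ip{\sA,v_0\phi e_0\theta}.
\end{align*}
By \eqref{Eq:Normal}, the right-hand sides differ by $O(|\theta|\err^2)$.
\end{proof}

\begin{proposition}\label{Prop:Calib}
Let $W=N\theta$ and $V=\frac1{m(m-1)}NZ_\theta-\frac1mN|\theta|^2v_0$.
Then
\[
2\ip{\tn\Phi,\omega}-|\omega|^2=\dv V+O\big(\err|\nabla W|+N|\theta|\err^2+N|\theta|^2\err\big).
\]
\end{proposition}

\begin{proof}
Let $\equiv$ denote equality up to errors of the stated size.
Since $N^{1-m}Z_i$ is divergence free, Lemma~\ref{Lem:Z} gives
\begin{align*}
\dv(NZ_\theta)&=\sum_i\ip{Z_i,\nabla W_i}+(m-1)N\ip{Z_\theta,\nabla\log N}\\
&\equiv2(m-1)\ip{\theta,v_0(W)}+2m(m-1)\ip{\tn\Phi,\omega}.
\end{align*}
By \eqref{Eq:Basic} and \eqref{Eq:Normal}, we have $\dv(Nv_0)=N(n+O(\err))$ and $v_0(\log N)=1+O(\err)$.
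Writing $|\theta|^2=|W|^2/N^2$ and using \eqref{Eq:Components}, we find
\[
\dv(N|\theta|^2v_0)\equiv2\ip{\theta,v_0(W)}+(n-2)N|\theta|^2\equiv2\ip{\theta,v_0(W)}+m|\omega|^2 .
\]
The terms containing $v_0(W)$ cancel in $\dv V$.
\end{proof}

\section{The model sections}\label{Sec:Model}

From now on until the end of Section~\ref{Sec:Rigid}, let $k\le4$ and $p=\min\{m,4\}$.
We will use that $2\le p\le4$ and $k\le p\le m$.
There are two parameters, $T\ge1$ and a small $\eps>0$.
Let $\cost=T^{-1}\ell^{-2}$ where $\ell\le e^T$, and $\cost=0$ elsewhere.
Since $k\le p\le4$,
\begin{equation}\label{Eq:Cost}
\int_\Sigma\cost^2\le T^{-2}\int_{\{\ell\le e^T\}}\ell^{-p}\lesssim T^{-1}.
\end{equation}

\subsection{Boundary data}

Fix $\eta\in C^\infty(\R,[0,1])$ with $\eta(0)=1$ and $\eta=0$ on $[1,\infty)$.
Let $\iota=(\iota_1,\dots,\iota_{k+1})=(x/\ell,\log\ell)$ and $\iota_0=0$.
For $\alpha=0,\dots,k+1$ we put
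\[
\psi_*=\eta(T^{-1}\log\ell),\qquad f_\alpha=\psi_*^8\,e^{\iota_\alpha/T}.
\]
These functions are supported in $\{\ell\le e^T\}$ and satisfy
\begin{equation}\label{Eq:fBounds}
\psi_*^8\lesssim f_\alpha\lesssim\psi_*^8,\qquad
|\nabla f_\alpha|\lesssim\frac{\psi_*^7}{T\ell},\qquad
|\nabla^2f_\alpha|\lesssim\frac{\psi_*^6}{T\ell^2}.
\end{equation}
For $y=(u,s)\in\R^k\times\R$ let $P_\alpha(y)=8\eta'(s/T)u+\eta(s/T)q_\alpha$, where $q_0=0$, $q_i=e_i-u_iu$ and $q_{k+1}=u$.
Then, where $\psi_*>0$,
\[
\xi_\alpha:=\nabla\log f_\alpha=\frac{P_\alpha(\iota)}{T\ell\psi_*}.
\]

On the collar we define the tuple $\bPsi=(\Psi_\alpha)$ and the one-form $\omega^*=(\omega_\alpha^*)$ by
\begin{gather*}
\Psi_\alpha=\sigma\big(e^{t/2}f_\alpha+\tfrac1me^{-t/2}(\nabla f_\alpha)e_0\big),\\
\omega^*_{\alpha,\nu}=0,\qquad
\omega^*_{\alpha,X}=e^{-t/2}\big(\ip{X,\nabla f_\alpha}\sigma-\tfrac1mX\sigma\nabla f_\alpha\big)\quad\text{for }X\perp\nu .
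\end{gather*}
By \eqref{Eq:sigma}, the form $\omega^*_\alpha$ takes values in $\cS_+$ and $\sum_jX_j\omega^*_{\alpha,X_j}=0$.
Together with \eqref{Eq:Collar} and \eqref{Eq:fBounds}, this gives
\begin{equation}\label{Eq:Model}
|\tn\bPsi-\omega^*|\lesssim\cost
\qquad\text{and}\qquad
\ip{\tn\Xi,\omega_\alpha^*}=0\ \text{ for every section $\Xi$ of $\cS_-$.}
\end{equation}

\subsection{Reading off the position}

In the collar, $|\Psi_\alpha|^2$ is approximately $e^tf_\alpha^2$.
These $k+2$ numbers determine $x$ and $t$, and hence $e^{-t}\xi_\alpha$.
We use this to define functions $\theta_\alpha$ for an arbitrary tuple.

Fix a smooth function $\chi_0\colon\R^{k+1}\to[0,1]$ with bounded gradient which equals $1$ on $\{|u|\le1,\,s\ge0\}$ and vanishes outside $\{|u|<2,\,s>-1\}$.
Put $\psi(y)=\eta(s/T)\chi_0(y)$, so that $\psi\circ\iota=\psi_*$.
Fix also $\zeta\in C^\infty(\R,[0,1])$ with $\zeta=1$ on $(-\infty,\frac12]$ and $\zeta=0$ on $[1,\infty)$.

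Let $\bPhi=(\Phi_0,\dots,\Phi_{k+1})$ be an element of $\cS^{k+2}$, and put $N_\alpha=|\Phi_\alpha|^2$ and $N=\sum N_\alpha$.
If all $N_\alpha$ are positive, we define $y=(y_1,\dots,y_{k+1})=(u,s)$ and
\begin{gather*}
y_\alpha=\frac T2\log\frac{N_\alpha}{N_0},\qquad\psi=\psi(y),\qquad
\Theta=\frac{\psi^{13}e^{-s}}{N_0},\qquad\vartheta=\min\{\Theta,\eps\},\\
\theta_\alpha=T^{-1}\zeta(\Theta/\eps)\,\psi^2\,\Theta\,P_\alpha(y),\qquad
\Omega(\bPhi)=\big(\omega(\Phi_\alpha,\theta_\alpha)\big)_\alpha .
\end{gather*}
Otherwise we set $\psi$, $\Theta$, $\vartheta$, $\theta_\alpha$ and $\Omega$ equal to zero.
Where $\psi>0$ we have $|y_\alpha|\le2T$, so that
\begin{equation}\label{Eq:Comparable}
N\lesssim N_\alpha\qquad\text{and}\qquad|\theta_\alpha|\lesssim T^{-1}\psi^2\vartheta\le\eps T^{-1}.
\end{equation}
In particular, $\theta_\alpha$ and $\Omega$ are smooth functions of $\bPhi\ne0$.
We take $\eps$ so small that $|\theta_\alpha|\le1$.
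When $\bPhi$ is a section, an index $\alpha$ on $\delta$, $\beta$, $\err$, $W$ or $V$ refers to the quantity of Section~\ref{Sec:Calib} for the pair $(\Phi_\alpha,\theta_\alpha)$.

\begin{lemma}\label{Lem:Lip}
On each fibre, $|\Omega(\bPhi)-\Omega(\bPhi')|\lesssim\eps|\bPhi-\bPhi'|$.
\end{lemma}

\begin{proof}
Let $d$ denote the differential along the fibre.
Where $\psi>0$,
\[
|d\theta_\alpha|\lesssim T^{-1}\psi\vartheta\big(|dy|+|d\log N_0|\big)\lesssim\eps N^{-1/2},
\]
and $d\theta_\alpha=0$ at all other nonzero points.
The form $\omega(\Phi,\theta)$ is linear in $\theta$ and homogeneous of degree one in $\Phi$.
Hence $|d\Omega|\lesssim\eps$ away from the origin, and $\Omega$ is continuous at the origin.
\end{proof}

\begin{lemma}\label{Lem:Model}
On $\cC$ we have $|\Omega(\bPsi)-\omega^*|\lesssim_\eps\cost$.
If $\bPhi$ is admissible and equals $\bPsi$ on $\Sigma$, then on $\Sigma\cap\{N>0\}$
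\[
\delta_\alpha=0,\qquad N\vartheta^p\lesssim_\eps\ell^{-p},\qquad
\big|\ip{V_\alpha,\nu}-\tfrac1m|\nabla f_\alpha|^2\big|\lesssim_\eps\cost^2 .
\]
\end{lemma}

\begin{proof}
On $\Sigma$, we obtain $\Psi_\alpha$ from $\sigma$ by right multiplication with the two vectors $f_\alpha e_0+\frac1m\nabla f_\alpha$ and $e_0$.
Conjugation by them preserves the span of $e_0,\dots,e_k$, so \eqref{Eq:sigma} gives $\delta_\alpha=0$.
For the estimates we distinguish two regions, with a large constant $\Lambda=\Lambda(\eps)$.

Suppose first that $\psi_*^3\ell<\Lambda$.
Then $\psi_*^6\lesssim_\eps\ell^{-2}$, and \eqref{Eq:fBounds} gives
\[
|\bPsi|\lesssim_\eps T\cost\qquad\text{and}\qquad|\nabla f_\alpha|+|\nabla^\Sigma\bPsi|\lesssim_\eps\cost .
\]
By \eqref{Eq:Flux}, $|\ip{V_\alpha,\nu}|\lesssim|\theta_\alpha||\bPsi||\nabla^\Sigma\bPsi|+|\theta_\alpha|^2|\bPsi|^2$.
All claims now follow from \eqref{Eq:Comparable}.

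Suppose next that $\psi_*^3\ell\ge\Lambda$, and put $\varsigma=(T\ell\psi_*)^{-1}$.
Then $|\xi_\alpha|\lesssim\varsigma$ and
\begin{equation}\label{Eq:Core}
f_\alpha\big(\varsigma/\ell+\varsigma^2+|\nabla\xi_\alpha|\big)\lesssim\cost .
\end{equation}
Since $|\Psi_\alpha|^2=e^tf_\alpha^2(1+e^{-2t}|\xi_\alpha|^2/m^2)$, we have $|y-\iota|\lesssim T\varsigma^2\le\psi_*/(\Lambda\ell)$.
Thus $\psi/\psi_*$, $\ell e^{-s}$ and $e^{-t}N_0/\psi_*^{16}$ are all $1+O((\Lambda\ell)^{-1})$.
It follows that $\Theta\lesssim(\psi_*^3\ell)^{-1}$.
This gives $N\vartheta^p\lesssim\ell^{-p}$, and also $\Theta\le\eps/2$ if $\Lambda$ is large.
Consequently,
\[
\theta_\alpha=e^{-t}\xi_\alpha+O(\varsigma/\ell).
\]
As $\omega^*_\alpha=\omega(e^{t/2}f_\alpha\sigma,e^{-t}\xi_\alpha)$ and $|\Psi_\alpha-e^{t/2}f_\alpha\sigma|\lesssim f_\alpha\varsigma$, the bound for $\Omega(\bPsi)-\omega^*$ follows from \eqref{Eq:Core}.

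It remains to compute the flux on $\Sigma$, for which we drop the index $\alpha$.
For tangential $X$,
\[
Nb_i(\nu,X)=\ip{X\Psi_+e_i,\Psi_+}-\ip{X\Psi_-e_i,\Psi_-}
=f^2\big\langle X,\ \partial_i+m^{-2}(2\xi_i\xi-|\xi|^2\partial_i)\big\rangle .
\]
Hence $N^{1-m}b_i(\nu,\cdot)=f^{2-2m}(\partial_i+F_i(\xi))$, where $F_i$ is smooth and vanishes to second order at $0$.
By \eqref{Eq:Flux},
\[
\ip{Z_i,\nu}=2(m-1)\xi_i+O(\varsigma^3+\varsigma|\nabla\xi|).
\]
Since $N/f^2$ and $\ip{v_0,\nu}$ are $1+O(\varsigma^2)$, we conclude that
\[
\ip{V,\nu}=\tfrac1mf^2\big(|\xi|^2-|\theta-\xi|^2\big)+O\big(f^2\varsigma^4+f^2\varsigma^2|\nabla\xi|\big).
\]
By \eqref{Eq:Core}, this is $\frac1m|\nabla f|^2+O(\cost^2)$.
\end{proof}

\section{The lower energy bound}\label{Sec:Lower}

We now integrate Proposition~\ref{Prop:Calib}.
The errors are controlled by the Hardy inequality of Lemma~\ref{Lem:Hardy}, which needs no information about the geometry of $M$.

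\begin{proposition}\label{Prop:Lower}
There is an $\eps_0>0$, independent of $T$ and $w$, with the following property.
Let $\eps\le\eps_0$, let $\bPhi$ be an admissible tuple with $\bPhi=\bPsi$ on $\Sigma$, and put $\Omega=\Omega(\bPhi)$.
Then
\[
\int_{\hat M}\big(2\ip{\tn\bPhi,\Omega}-|\Omega|^2\big)
\ge\frac1m\sum_\alpha\norm{\nabla f_\alpha}_\Sigma^2-C\eps\norm{\tn\bPhi-\Omega}_{\hat M}^2-\frac{C_\eps}T .
\]
\end{proposition}

\begin{proof}
Let $\cE=\norm{\tn\bPhi-\Omega}_{\hat M}^2$.
Integrals are taken over the set where the relevant section does not vanish.
They are all finite, because $\bPhi$ is admissible.

\emph{Step 1: the frames.}
Apply Lemma~\ref{Lem:Hardy} to a single $\Phi_\alpha$ with $h=|r_a|^2$, which vanishes on $\Sigma$ by Lemma~\ref{Lem:Model}.
By \eqref{Eq:Rate} and $m\ge2$, we may take $G=4|\cA_{v_0}|+2|\sA|$ for $a=0$.
For $a\ge1$ we add $2|r_0|$ to $G$ and use the result for $a=0$.
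With \eqref{Eq:Normal}, this gives $\int N_\alpha\delta_\alpha^2\lesssim\cE+\eps^2\int N_\alpha\delta_\alpha^2$.
For small $\eps$, therefore,
\begin{equation}\label{Eq:Frames}
\int N_\alpha\err_\alpha^2\lesssim\cE .
\end{equation}

\emph{Step 2: the position.}
From here on, $\cA$, $v=v_0$ and $\tau=|r_0|$ refer to the whole tuple $\bPhi$, and $\beta=N^{-1/2}(\tn\bPhi-\Omega)$.
If $v^\alpha$ is the vector field $v_0$ of $\Phi_\alpha$, then
\[
N\tau^2=\sum_\alpha|\Phi_\alpha e_0-v\Phi_\alpha|^2\ge\sum_\alpha N_\alpha|v^\alpha-v|^2 .
\]
Hence \eqref{Eq:Basic} and \eqref{Eq:Comparable} give
\begin{equation}\label{Eq:dy}
T|\cA|\lesssim T|\beta|+\psi^2\vartheta,\qquad\text{and}\qquad
|\nabla y|\lesssim T\tau+T|\cA|\quad\text{where }\psi>0 .
\end{equation}
Put $\mu=\min\{T\tau,\eps\}$, $h_1=\psi^4\vartheta^p$ and $h_2=(T\tau)^2\mu^{p-2}$.
We estimate
\[
I_1=T^{-2}\int Nh_1,\qquad I_2=T^{-2}\int Nh_2,\qquad I_3=T^{-2}\int N\psi^2\vartheta^2|\nabla y|^2
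\]
in terms of $\cE$ and $B=T^{-2}\int_\Sigma N(h_1+h_2)$.

On $\Sigma$ we have $N\tau^2\le|\bPsi e_0-\nu\bPsi|^2=4|\bPsi_-|^2$.
By \eqref{Eq:fBounds}, it follows that $T\tau\lesssim(\psi_*\ell)^{-1}$ and $N\lesssim\psi_*^{14}$, so $Nh_2\le N(T\tau)^p\lesssim\ell^{-p}$.
Lemma~\ref{Lem:Model} and \eqref{Eq:Cost} now yield
\begin{equation}\label{Eq:B}
B\lesssim_\eps T^{-1}.
\end{equation}

We have $(\psi\vartheta)^4\le\eps^{4-p}h_1$.
If $T\tau>\psi\vartheta$, then $\psi\vartheta\le\mu$, and so $(\psi\vartheta)^2(T\tau)^2\le\eps^{4-p}h_2$.
Thus \eqref{Eq:dy} implies
\begin{equation}\label{Eq:I3}
I_3\lesssim\eps^2\cE+\eps^{4-p}(I_1+I_2).
\end{equation}

By \eqref{Eq:Rate}, $v(h_2)\ge-ph_2-2p\sqrt{h_2}\,\mu^{(p-2)/2}T|\cA|$.
Since $p\le m$ and $\tau\le1$, Lemma~\ref{Lem:Hardy} applies to $\bPhi$ and $h_2$ with $G=C\mu^{(p-2)/2}T|\cA|$.
By \eqref{Eq:dy} and Young's inequality,
\[
G^2\lesssim\eps^{p-2}T^2|\beta|^2+\mu^{p-2}(\psi^2\vartheta)^2
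\le\eps^{p-2}T^2|\beta|^2+\lambda h_2+C_\lambda h_1
\]
for every $\lambda>0$.
Choosing $\lambda$ small, we obtain
\begin{equation}\label{Eq:I2}
I_2\lesssim B+\eps^{p-2}\cE+I_1 .
\end{equation}

Where $\psi>0$, we have $v(\log N_0)\le1+C|\cA|$ by \eqref{Eq:Basic}.
The definition of $\Theta$ then shows that
\[
v(h_1)\ge-ph_1-Ch_1\big(|\cA|+|\nabla y|/\psi\big).
\]
Lemma~\ref{Lem:Hardy} with $G=C\sqrt{h_1}(|\cA|+|\nabla y|/\psi)$, together with $|\cA|\lesssim|\beta|+\eps$, gives
\begin{equation}\label{Eq:I1}
I_1\lesssim B+\eps^p\cE+\eps^2I_1+\eps^{p-2}I_3 .
\end{equation}

Inserting \eqref{Eq:I3} and \eqref{Eq:I2} into \eqref{Eq:I1}, we get $I_1\lesssim B+\eps^p\cE+\eps^2I_1$.
For small $\eps$, we conclude that
\begin{equation}\label{Eq:Closed}
I_1\lesssim B+\eps^p\cE\qquad\text{and}\qquad I_3\lesssim B+\eps^2\cE .
\end{equation}

\emph{Step 3: the error terms.}
We have $W_\alpha=T^{-1}\zeta(\Theta/\eps)e^{2y_\alpha/T}\psi^{15}e^{-s}P_\alpha(y)$, with $y_0=0$.
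Apart from the factor $\zeta$, this is a function of $y$.
Therefore
\[
|\nabla W_\alpha|\lesssim T^{-1}N\big(\psi\vartheta|\nabla y|+\mathbf 1_{\{\Theta\ge\eps/2\}}\psi^2\vartheta(1+|\beta|)\big).
\]
With \eqref{Eq:Comparable} and \eqref{Eq:Closed}, this gives
\[
\int\Big(\frac{|\nabla W_\alpha|^2}{N_\alpha}+N_\alpha|\theta_\alpha|^4\Big)
\lesssim I_3+\eps^{2-p}I_1+\eps^2\cE\lesssim\eps^2\cE+\eps^{-2}B .
\]
The error in Proposition~\ref{Prop:Calib} for $(\Phi_\alpha,\theta_\alpha)$ is at most a constant times
\[
\eps N_\alpha\err_\alpha^2+\eps^{-1}\big(|\nabla W_\alpha|^2/N_\alpha+N_\alpha|\theta_\alpha|^4\big).
\]
By \eqref{Eq:Frames} and \eqref{Eq:B}, its integral is at most $C\eps\cE+C_\eps/T$.

\emph{Step 4: the divergence theorem.}
The field $V_\alpha$ is piecewise smooth on $\{N>0\}$, where it vanishes near the zeros of $\Phi_\alpha$.
Its normal component is continuous across $\dM$ by \eqref{Eq:Flux}.
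We apply the divergence theorem to $(1-\zeta(N/\lambda))V_\alpha$ and let $\lambda\to0$.
Since $|V_\alpha|\lesssim N(1+|\cA|)$, the derivative of the cutoff contributes at most
\[
C\int_{\{0<N\le\lambda\}}\big(N+|\tn\bPhi|^2\big)\longrightarrow0 .
\]
Hence $\int\dv V_\alpha=\int_\Sigma\ip{V_\alpha,\nu}$.
By Lemma~\ref{Lem:Model} and \eqref{Eq:Cost}, this differs from $\frac1m\norm{\nabla f_\alpha}_\Sigma^2$ by at most $C_\eps/T$.
Summing over $\alpha$ completes the proof.
\end{proof}

\section{Rigidity}\label{Sec:Rigid}

Lemma~\ref{Lem:Upper} prescribes only half of the boundary values, whereas Proposition~\ref{Prop:Lower} requires all of them.
The collar allows us to pass from one to the other.

\begin{proof}[Proof of Theorem~\ref{Thm:Mass}]
The warped product has $H=m$.
It therefore suffices to assume $\mass(M)\le0$ and to show that $M$ is the warped product.

Let $\rho>0$.
For $R>0$ consider $H_R=\min\{H-m,\,R\,\mathbf 1_{K_R}\}$, where the $K_R$ form a compact exhaustion of $\dM$.
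By \ref{F3}, this function is bounded and integrable, and $H_R\ge-m$.
Fix $R$ so that $\int_{\dM}H_R\ge-\rho$.
Let $w$ be small and $\eps=w^3$.
Below, $o(1)$ denotes quantities tending to $0$ as $T\to\infty$ with $R$ and $w$ fixed.

Let $\Phi_\alpha$ be given by Lemma~\ref{Lem:Upper} for $f_\alpha$ and $\lambda=1/T$.
On $\cC$ put $\gamma=\bPhi-\bPsi$.
Then $\gamma_+=0$ on $\Sigma$, and
\begin{equation}\label{Eq:Upper}
\norm{\tn\bPhi}_{\hat M}^2+m\norm\gamma_\Sigma^2+\tfrac12\int_{\dM}H_R|\bPhi|^2
\le\tfrac1m\sum_\alpha\norm{\nabla f_\alpha}_\Sigma^2+o(1).
\end{equation}
Choose $\chi=\chi(t)\in[0,1]$ with $\chi(0)=1$, $\chi=0$ near $t=-w$ and $|\chi'|\le2/w$.
The tuple $\bPhi'=\bPhi-\chi\gamma_-$ is admissible and equals $\bPsi$ on $\Sigma$.
Put
\[
\Omega=\Omega(\bPhi'),\qquad\cB=\tn\bPhi-\Omega,\qquad\cR=\tn(\chi\gamma_-),\qquad
\cX^2=\norm\cB_{\hat M}^2+\norm\gamma_\Sigma^2 .
\]
We show that $\cX$ can be made arbitrarily small.

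By \eqref{Eq:Model}, $\ip{\cR,\omega^*}=0$.
Thus
\[
|\tn\bPhi|^2=|\cB|^2+2\ip{\tn\bPhi',\Omega}-|\Omega|^2+2\ip{\cR,\Omega-\omega^*},
\]
where the last term is supported in $\cC$.
Proposition~\ref{Prop:Lower} for $\bPhi'$ and \eqref{Eq:Upper} now give
\begin{equation}\label{Eq:Main}
\norm\cB_{\hat M}^2+m\norm\gamma_\Sigma^2+\tfrac12\int_{\dM}H_R|\bPhi|^2
\le C\eps\norm{\cB-\cR}_{\hat M}^2+2\norm\cR_\cC\norm{\Omega-\omega^*}_\cC+o(1).
\end{equation}
The terms $\norm{\nabla f_\alpha}_\Sigma^2$ have cancelled.

Integrating the first equation of \eqref{Eq:Collar} from $t=0$, we find on every slice $\Sigma_t$ of the collar that
\begin{equation}\label{Eq:ODE}
\norm\gamma_{\Sigma_t}\le\norm\gamma_\Sigma+C\sqrt w\,\norm{\tn\gamma}_\cC,\qquad
\norm{\gamma_+}_{\Sigma_t}\le C\sqrt w\,\norm{\tn\gamma}_\cC .
\end{equation}
By Lemmas~\ref{Lem:Lip} and~\ref{Lem:Model}, we have $|\Omega-\omega^*|\le C\eps|\gamma|+C_\eps\cost$ on $\cC$.
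With \eqref{Eq:Model}, this gives $|\tn\gamma|\le|\cB|+C\eps|\gamma|+C_\eps\cost$.
For small $w$, it follows from \eqref{Eq:ODE} and \eqref{Eq:Cost} that
\begin{gather*}
\norm\gamma_\cC+\norm{\tn\gamma}_\cC\le C\cX+o(1),\\
\norm\cR_\cC\le Cw^{-1}\cX+o(1),\qquad
\norm{\Omega-\omega^*}_\cC\le C\eps\cX+o(1).
\end{gather*}
So the right-hand side of \eqref{Eq:Main} is at most $Cw\cX^2+o(1)$.

On $\dM=\Sigma_{-w}$ we have $|\bPsi_+|\lesssim1$ and $|\bPsi_-|\lesssim1/T$.
Hence
\[
\int_{\dM}H_R|\bPhi|^2\ge\int_{\dM}H_R|\bPsi|^2
-C\norm{H_R}_{\dM}\big(\norm{\gamma_+}_{\dM}+T^{-1}\norm\gamma_{\dM}\big)-m\norm\gamma_{\dM}^2 .
\]
By dominated convergence, the first term on the right tends to $(k+2)e^{-w}\int H_R\ge-C\rho$.
We estimate the other two by \eqref{Eq:ODE} and insert the result into \eqref{Eq:Main}.
Since $m\ge2$, this yields
\[
\cX^2\le\norm\cB_{\hat M}^2+\tfrac m2\norm\gamma_\Sigma^2
\le C\sqrt w\,\cX^2+C\sqrt w\,\norm{H_R}_{\dM}\cX+C\rho+o(1).
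\]
For small $w$, we conclude that $\limsup_{T\to\infty}\cX^2\lesssim\rho+w\norm{H_R}_{\dM}^2$.
Choosing $\rho$, $R$, $w$ and $T$ in this order, we obtain a sequence along which $w\to0$, $T\to\infty$ and $\cX\to0$.

Along this sequence, $\Phi_0\to\sigma$ in $L^2_{\mathrm{loc}}(\dM)$.
On $M$ we have $|\tn\Phi_0|\le|\cB|+CT^{-1}|\Phi_0|$ by \eqref{Eq:Comparable}.
Let $K\subset M$ be a compact connected Lipschitz domain containing a nonempty open part of $\dM$.
A $\tn$-parallel section vanishing on that part vanishes on $K$, so Rellich's theorem gives
\[
\norm\Phi_{H^1(K)}\le C_K\big(\norm{\tn\Phi}_K+\norm\Phi_{K\cap\dM}\big)
\]
for all $\Phi$.
Therefore $\Phi_0$ is bounded in $H^1(K)$, and $\tn\Phi_0\to0$ in $L^2(K)$.
Exhausting $M$ by such domains and passing to a weak limit, we find a $\tn$-parallel section on $M$ with boundary value $\sigma$.
Lemma~\ref{Lem:Split} shows that $M$ is the warped product.
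\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Horoball}]
Identify the given open subset with $\cC_{(0,\infty)}$, where $\Sigma=\R^m$.
Closed balls of radius $\frac12$ about points of $\cC_{[1,\infty)}$ are compact subsets of $\cC_{(0,\infty)}$.
Hence $\cC_{[1,\infty)}$ is closed in $M$.
It follows that $M\setminus\cC_{(1,\infty)}$ is a complete connected manifold with boundary $\{t=1\}$.
It satisfies \ref{F1}--\ref{F3} with $k=m\le4$ and $H=m$.
By Theorem~\ref{Thm:Mass} it is a horoball, and so $M=\Hyp^n$.
\end{proof}

\section{Flexibility}\label{Sec:Flex}

In this section, constants may also depend on $d$.

\begin{proof}[Proof of Theorem~\ref{Thm:Flex}]
On $\R^k$ consider the tracefree symmetric tensor
\[
S=\ell^{-4}\big(x\otimes x-\tfrac1k|x|^2\,\mathrm{id}\big).
\]
This tensor and its first two derivatives are $O(\ell^{-2})$.
With $r=|x|$, we compute
\begin{align*}
\sum_{i,j}\partial_i\partial_jS_{ij}
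&=\tfrac{k-1}k(r\partial_r+k)(r\partial_r+k+2)\ell^{-4}\\
&=\tfrac{k-1}k\big((k-2)(k-4)\ell^{-4}+8(k-4)\ell^{-6}+24\ell^{-8}\big).
\end{align*}
For $k\ge5$, this is at least $2\ell^{-4}$.

Let $\varphi_0\in C^\infty(\R)$ be positive on $(-d,0)$ and zero elsewhere.
Put $\varphi=\lambda\varphi_0^2$ with a small $\lambda>0$, so that $(\varphi')^2\lesssim\lambda\varphi$.
The metrics $g_t=\exp(\varphi(t)S)\oplus g_Q$ on $\Sigma$ all have the same volume element.
For small $\lambda$,
\[
\scal(g_t)=\varphi\sum_{i,j}\partial_i\partial_jS_{ij}+O(\varphi^2\ell^{-4})\ge\varphi\ell^{-4}.
\]

Let $g=U^2dt^2+e^{2t}g_t$, where $U=U(t,x)$ takes values in $[\frac12,1]$.
This metric is uniformly equivalent to that of $\cC_\R$, hence complete.
The slices have shape operator $U^{-1}(\mathrm{id}+\frac12\varphi'S)$ and mean curvature $m/U$.
The Gauss and Riccati equations give
\begin{align*}
\scal(g)+nm={}&\Big[e^{-2t}\scal(g_t)-\frac{(\varphi')^2|S|^2}{4U^2}\Big]\\
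&+\Big[\frac{2m\,\partial_tU}{U^3}-\frac{2e^{-2t}\Delta_{g_t}U}U+nm(1-U^{-2})\Big],
\end{align*}
where $\Delta=\dv\nabla$.
We fix $\lambda$ so small that the first bracket is at least $\frac12\varphi\ell^{-4}$.
The choice $U=1$ proves \ref{Flex1}.

For \ref{Flex2}, let $\chi(t)\in[0,1]$ vanish for $t\le-2d/3$ and equal $1$ for $t\ge-d/3$.
Put
\[
U=1-\lambda'\chi(t)e^{-\Lambda t}\ell^{-2k}.
\]
For $-d/3\le t\le0$, the second bracket is at least $(2m\Lambda-C)(1-U)$.
Here $C$ is independent of $\Lambda$ and $\lambda'$ as long as $U\ge\frac12$.
We fix $\Lambda\ge C$.
For $-2d/3\le t\le-d/3$, the second bracket is $O(\lambda'\ell^{-2k})$, and the first bracket dominates it if $\lambda'>0$ is small.
For $t\le-2d/3$ it vanishes.
Thus $\scal(g)\ge-nm$.
At $t=0$ the induced metric is $g_\Sigma$, and $H-m=m(1-U)/U$ is positive and $O(\ell^{-2k})$.
\end{proof}

\appendix

\section{Auxiliary lemmas}

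\subsection{A Hardy inequality}

We use the notation of Section~\ref{Sec:Calib}.

\begin{lemma}\label{Lem:Hardy}
Let $\Phi$ be an admissible section of a direct sum of copies of $\cS$.
Let $h\ge0$ be bounded and locally Lipschitz on $\{N>0\}$, with $|\Phi||\nabla h|$ bounded.
Suppose that
\[
v_0(h)-2h|\sA|\ge-mh-\sqrt h\,G
\]
almost everywhere on this set.
Then
\[
\int_{\hat M}Nh\le2\int_\Sigma Nh+\int_{\hat M}NG^2 .
\]
\end{lemma}

\begin{proof}
The vector field $hNv_0$, extended by zero, is Lipschitz with compact support.
By \eqref{Eq:Basic} and $n=m+1$, its divergence is at least $N(h-\sqrt h\,G)\ge\frac12N(h-G^2)$.
Its flux through $\Sigma$ is at most $\int_\Sigma Nh$.
\end{proof}

\subsection{Killing spinors and splitting}

The following is a version with boundary of an argument of Baum \cite{Baum}.

\begin{lemma}\label{Lem:Split}
Assume \ref{F1} and \ref{F2}.
If $\tn\Phi=0$ on $M$ and $\Phi=\sigma$ on $\dM$, then $M$ is isometric to $\cC_{(-\infty,0]}$ with $\Sigma=\dM$.
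\end{lemma}

\begin{proof}
The section $\Phi$ is smooth and has no zeros.
From $\nabla_X\Phi=\frac12X\Phi e_0$ we get $\nabla N=Nv_0$ and $\nabla^2N=Ng$.
Hence $|\nabla N|^2-N^2$ is constant.
On $\dM$ we have $N=1$ and $v_0=\nu$, so this constant is zero.
Thus $t=\log N$ satisfies $|\nabla t|=1$ and $\nabla^2t=g-dt^2$, and on $\dM$ we have $t=0$ and $\nabla t=\nu$.

The flow lines of $-\nabla t$ starting on $\dM$ never return to it, because $t$ decreases.
By completeness they exist for all time.
The formula for the Hessian shows that they define an injective local isometry $\cC_{(-\infty,0]}\to M$ which maps boundary onto boundary.
Its image is open, and it is closed because $\cC_{(-\infty,0]}$ is complete.
As $M$ is connected, the map is onto.
\end{proof}

\end{document}
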